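\documentclass[10pt]{amsart}

\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bZ}{\overline{\mathcal Z}}
\newcommand{\red}{/\!\!/}
\newcommand{\pH}{{}^p\!H}
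\newcommand{\res}{\operatorname{Res}}

\begin{document}

\title{Localization theorems at singular values of the moment map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact symplectic manifold with a Hamiltonian action of a compact connected Lie group $K$, and let $M_0$ be the reduction at zero. The localization formulas of Jeffrey-Kirwan, Guillemin-Kalkman and Jeffrey-Kogan compute intersection numbers on $M_0$ when zero is a regular value of the moment map. We remove this hypothesis and put no other condition on the action in its place. Using residues we define a subspace of $H^*_K(M)$, prove that it maps canonically onto the intersection cohomology $IH^*(M_0)$, and prove that the intersection pairing is given on it by the Jeffrey-Kirwan formula. Results of this kind were known for circle actions and for weakly balanced actions; we show that the subspace used in the weakly balanced case is too small in general. The proof rests on a decomposition theorem for symplectic quotients. This also proves the conjecture of Kiem and Woolf that the Kirwan map $H^*_K(M)\to IH^*(M_0)$ is surjective whenever the moment map is proper.
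\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a compact connected symplectic manifold on which a compact connected Lie group $K$ acts with moment map $\mu$. Suppose that $Z=\mu^{-1}(0)$ is not empty, and let $M_0=Z/K$. When zero is a regular value, two theorems together determine the cohomology of $M_0$ and its pairing. The first says that the Kirwan map $\kappa_0:H^*_K(M)\to H^*(M_0)$ is onto \cite{Ki}. The second is a localization formula. For a torus $K=T$, Jeffrey and Kirwan \cite{JK} proved that
\begin{equation}\label{eq:JK}
\int_{M_0}\kappa_0(\eta)e^{\omega_0}=c\,\res^\Lambda\Big(\sum_F e^{i\mu(F)(X)}\int_F\frac{\iota_F^*(\eta e^{\omega})}{e(\nu(F))}\,[dX]\Big).
\end{equation}
Here $F$ runs over the components of $M^T$, $e(\nu(F))$ is the equivariant Euler class of the normal bundle, $\res^\Lambda$ is the residue attached to a cone $\Lambda\subset\ft$, and $c\ne0$ is a constant. Jeffrey and Kogan \cite{JKo} derived \eqref{eq:JK} by symplectic cutting. They also found a family of further formulas, indexed by dendrites, which includes that of Guillemin and Kalkman \cite{GK}. Their method was carried over to noncompact manifolds in \cite{Sz}. All these formulas need zero to be a regular value.

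At a singular value $M_0$ is a stratified space. The group which carries a nondegenerate pairing $\langle\ ,\ \rangle$ is then the middle perversity intersection cohomology $IH^*(M_0)$. For circle actions it was computed, with its pairing, by Lerman and Tolman \cite{LT}. For other groups Kiem \cite{Kiem} and Kiem and Woolf \cite{KW} identified it with an explicit subspace of $H^*_K(Z)$, and Jeffrey, Kiem, Kirwan and Woolf \cite{JKKW} proved a residue formula on that subspace. These results assume that $Z$ has a point with finite stabilizer and that the action is \emph{weakly balanced}. The latter asks that the weights of the slice representations, for $M$ and for its fixed submanifolds, be distributed nearly symmetrically about the origin. It holds for moduli spaces of bundles on a curve, the subject of the recent papers \cite{BK,FT}, but it is a strong restriction.

Our main theorem makes neither assumption. In Section~\ref{sec:res} we define a functional $I_M$ on $H^*_K(M)$, which is a Jeffrey-Kirwan residue at a nearby regular value. We also define a graded subspace $V(M)\subset H^*_K(M)$ of \emph{admissible} classes. Roughly, a class is admissible if, for each stratum of $M_0$ with stabilizer $H$, its residues along the corresponding component of $M^H$ are polynomials on $\fh$ of cohomological degree less than half the codimension of the stratum. Let $T\subset K$ be a maximal torus with moment map $\mu_T$, and let $\varpi$ be the product of all the roots.

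\begin{theorem}\label{thm:main}
There is a canonical surjective linear map $\kappa_0:V(M)\to IH^*(M_0)$, and
\begin{equation}\label{eq:pairing}
\langle\kappa_0(\alpha),\kappa_0(\beta)\rangle=I_M(\alpha\beta)\qquad\text{for all }\alpha,\beta\in V(M).
\end{equation}
Hence $IH^*(M_0)$ is the quotient of $V(M)$ by the radical of the form $I_M(\alpha\beta)$. If some point of $Z$ has finite stabilizer, then for every generic $\epsilon\in\ft^*$
\begin{equation}\label{eq:main}
\langle\kappa_0(\alpha),\kappa_0(\beta)e^{\omega_0}\rangle
=c\lim_{s\to0^+}\res^\Lambda\Big(\varpi(X)\sum_F e^{i(\mu_T(F)-s\epsilon)(X)}\int_F\frac{\iota_F^*(\alpha\beta e^{\omega})}{e(\nu(F))}\,[dX]\Big),
\end{equation}
where $c\neq0$ does not depend on $\alpha,\beta$. Otherwise \eqref{eq:main} holds with its right side formed for the submanifold $N\subset M$ and the subgroup $L\subset K$ which are attached to the open stratum in Section~\ref{sec:fixed}.
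\end{theorem}

If zero is a regular value, every class is admissible and we recover the Jeffrey-Kirwan theorem. At a singular value some restriction on the classes is necessary, and our degree bound cannot be raised (Example~\ref{ex:sharp}). One might hope that the subspace used in \cite{Kiem,KW,JKKW} would serve for all actions. This is false, already for a two-dimensional torus (Example~\ref{ex:kiem}).

The surjectivity in Theorem~\ref{thm:main} comes from a statement which does not need $M$ to be compact. Let $\pi:EK\times_KZ\to M_0$ be the projection and put $\cC=R\pi_*\CC$. Kiem and Woolf \cite{KW,KW2} constructed a morphism from $\cC$ to the intersection complex $IC$ of $M_0$, and with it a Kirwan map $H^*_K(M)\to IH^*(M_0)$. They conjectured that this map is always onto \cite[Section~3]{KW}. They proved this for circles and for almost balanced actions, and they mention work of Tolman in support of the torus case.

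\begin{theorem}\label{thm:surj}
Let $M$ be a connected Hamiltonian $K$-manifold with proper moment map and $Z\neq\emptyset$. Then $\cC$ is a direct sum of shifted intersection complexes of strata, and $IC$ is one of the summands. Every morphism $\cC\to IC$ which is nonzero in degree zero over the open stratum induces a surjection $H^*_K(M)\to IH^*(M_0)$. In particular the conjecture of Kiem and Woolf is true.
\end{theorem}

For algebraic quotients the surjectivity is due to Woolf \cite{Wo}, and a general decomposition theorem to Kinjo \cite{Kin}. So Theorem~\ref{thm:surj} is new only in the symplectic category, whereas Theorem~\ref{thm:main} is, as far as we know, new for projective varieties too. Other targets for a Kirwan map at a singular value are studied in \cite{DRS,Hu}. (The introduction of \cite{Hu} describes the Kiem-Woolf map as not surjective in general; by Theorem~\ref{thm:surj} it always is.)

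We now describe the method. A symplectic quotient is algebraic locally but not globally, so $\cC$ splits locally, and the difficulty is that local splittings need not glue. We multiply $M$ by a projective variety $Y$, chosen so that zero becomes a regular value, and let the symplectic form of $Y$ shrink to zero. The cohomology of the resulting orbifolds defines a complex $\Psi$ on $M_0$. We never need a map from these orbifolds to $M_0$. The hyperplane class of $Y$ acts on $\Psi$ globally, and the hard Lefschetz property for this action can be checked locally. By a criterion of Deligne, $\Psi$ then splits globally. For suitable $Y$ the complex $\cC$ is a summand of $\Psi$ in any prescribed range of degrees, so it splits too. Finally, residues on fixed submanifolds detect the summands of $\cC$ one stratum at a time, and this singles out those on which the localization formula holds.

Several of these ingredients have antecedents. Auxiliary factors are used to perturb a quotient or to approximate $BK$ in \cite{MS,Te,Wo}. Local hard Lefschetz is used in \cite{KW} to split the cohomology of a blow-up. The idea of bounding degrees along stabilizers is Kiem's \cite{Kiem}.

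Section~\ref{sec:pre} collects what we need about singular reductions and intersection complexes. Section~\ref{sec:res} defines $I_M$ and $V(M)$. Theorem~\ref{thm:surj} is proved in Section~\ref{sec:surj}, and Theorem~\ref{thm:main} in Section~\ref{sec:loc}, which ends with the two examples.

\section{Singular reductions and other preliminaries}\label{sec:pre}

In this section $M$ is connected, $\mu$ is proper and $Z\ne\emptyset$. Apart from Lemma~\ref{lem:phi} the material is standard. Cohomology has complex coefficients, and $H^*_H$ stands for $H^*_H(pt)=S(\fh^*)^H$.

\subsection{Symplectic reduction.}
The \emph{strata} of $M_0$ are the connected components of its orbit type pieces. They are symplectic manifolds, finite in number, and they make $M_0$ a compact oriented pseudomanifold. Exactly one stratum $U$ is open, and it is dense \cite{SL}. We write $\dim M_0=2d$, and we let $2c_S$ be the real codimension of a stratum $S$.

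Let $x\in Z$ have stabilizer $H$, and split $\fk^*=\fh^*\oplus\fm$ invariantly. The local normal form (see \cite{SL}) provides a unitary $H$-module $W$, with quadratic moment map $\mu_W$, and identifies a neighborhood of $Kx$ with a neighborhood of the zero section in
\begin{equation}\label{eq:model}
K\times_H(\fm\times W),\qquad \mu[k,a,w]=k\cdot(a+\mu_W(w)).
\end{equation}
So near $[x]$ the space $M_0$ is $\mu_W^{-1}(0)/H$. By the Kempf-Ness theorem, the quotient map $q:W\to A=W\red H_\CC$ identifies this space with the affine variety $A$, and the orbit type pieces with smooth subvarieties \cite{Sch}. The stratum through $[x]$ corresponds to $W^H$, and the model is a product with $W^H$.

\subsection{Intersection complexes.}
We use bounded below complexes on $M_0$ whose cohomology sheaves are local systems of finite rank on the strata. The perverse $t$-structure is indexed as follows. A complex lies in ${}^pD^{\le k}$ if its restriction to each stratum $S$ vanishes in degrees above $c_S+k$. It lies in ${}^pD^{\ge k}$ if its $!$-restriction to each $S$ vanishes in degrees below $c_S+k$.

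For a local system $\cL$ on $S$, let $IC(S,\cL)$ be the intersection complex on $\bar S$ which restricts to $\cL$, in degree zero, on $S$. Thus $IC=IC(U,\CC)$. We call $IC(S,\cL)[-c_S-k]$ a \emph{block} of \emph{level} $k$ with \emph{support} $S$. It lies in ${}^pD^{\le k}\cap{}^pD^{\ge k}$. We need three facts \cite{BBD,GM}.
\begin{enumerate}
\item[(P1)] There is no nonzero morphism from a block to a block of higher level.
\item[(P2)] There is no nonzero morphism between blocks of equal level and different supports. Morphisms between blocks of equal level and equal support are the same as morphisms of their local systems.
\item[(P3)] Let $\mathcal D$ be the dualizing complex and $\DD=R\mathcal Hom(-,\mathcal D[-2d])$. Then $\DD$ takes a block of level $k$ to a block of level $-k$ with the same support. The intersection pairing is given by the isomorphism $IC\to\DD IC$ which extends the orientation of $U$.
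\end{enumerate}
The first two facts also hold over open subsets of $M_0$.

\subsection{Kirwan map.}
We write $Z_K=EK\times_KZ$, and similarly for other spaces. In any fixed range of degrees $EK$ may be replaced by a compact manifold, so proper base change applies to maps induced by proper equivariant maps \cite{BL}. The complex $\cC=R\pi_*\CC$ is constructible because of the product structure in \eqref{eq:model}. Its stalk at $[x]$ is $H^*_H$, and $H^*(M_0,\cC)=H^*_K(Z)$.

Whether or not zero is regular, the restriction $H^*_K(M)\to H^*_K(Z)$ is onto \cite{Ki}. Moreover, for a small ball $B_\delta\subset\fk^*$, the set $\mu^{-1}(B_\delta)$ retracts equivariantly onto $Z$ by a deformation \cite{Le}.

We normalize the Cartan model as in \cite{JK}, so that $\tilde\omega=\omega+i\mu$ is closed. This form vanishes on every orbit in $Z$. Since $\cH^0(\cC)=\CC$ and $\cH^1(\cC)=0$, the Leray spectral sequence gives a unique class $\omega_0\in H^2(M_0)$ with $\pi^*\omega_0=[\tilde\omega]|_Z$.

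\subsection{The fixed submanifold of a stratum.}\label{sec:fixed}
Given a stratum $S$, choose $x\in Z$ above it. Let $H$ be the stabilizer of $x$, and $N$ the component of $M^H$ through $x$. The centralizer of $H$ has Lie algebra $\fk^H$, and the center of $H$ is a central subgroup of it with Lie algebra $\fh^H$. So we can choose a closed connected subgroup $L$ of the centralizer with $\fk^H=\fl\oplus\fh^H$. The group $L\cap H$, which is the stabilizer of $x$ in $L$, is finite.

On $N$ the map $\mu$ takes $H$-invariant values, and its $\fh$-component is constant, hence zero. Therefore $N$ is a Hamiltonian $L$-manifold whose zero level is $Z_N=N\cap Z$. Let $N_0=Z_N/L$, and let $\phi:N_0\to M_0$ be the natural map.

\begin{lemma}\label{lem:phi}
\begin{enumerate}
\item[(a)] Over each stratum $S'$ of $M_0$ the map $\phi$ is a finite covering, possibly empty. Each component of $\phi^{-1}(S')$ lies in a single stratum of $N_0$.
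\item[(b)] The set $\phi^{-1}(S)$ is a nonempty open subset of the open stratum of $N_0$.
\item[(c)] The functor $\phi_*$ takes a block of level $k$ on $N_0$ to a sum of blocks of level $k-c_S$, whose supports have the same dimension as the original one. The summand of $\phi_*IC_{N_0}$ with support $S$ is $IC(S,\cM)$, where $\cM=(\phi_*\CC)|_S$ is semisimple.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $z\in Z_N$ have stabilizer $G\supset H$. In the model at $z$, the $H$-fixed points of $Z$ above the stratum of $[z]$ form $(K/G)^H\times W^G$. Each tangent space of $(K/G)^H$ is the image of $\fk^H$, hence of $\fl$. So the components of this compact manifold are $L$-orbits. Over a ball in $W^G$, the map $\phi$ is therefore the projection from finitely many copies of the ball, and the orbit type for $L$ is constant on each copy.

(b) If $z$ lies above $S$, then $G$ contains $H$ and is conjugate to it, so $G=H$. All nearby $H$-fixed points of $Z$ then lie in $(K/H)^H\times W^H$. They lie above $S$, and their stabilizer in $L$ is $L\cap H$.

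(c) Let $\cP=IC(\Sigma,\cL)$ on $N_0$, with $\dim\Sigma=2e$. The map $\phi$ is proper with finite fibers, so $\phi_*$ is exact and commutes with Verdier duality. By (a), $\phi_*\cP$ is constructible. Its stalks along a stratum of dimension $2e'$ are sums of stalks of $\cP$ along strata of dimension at least $2e'$. They vanish if $e'>e$, lie in degree zero if $e'=e$, and lie in degrees less than $e-e'$ if $e'<e$. The same applies to $IC(\Sigma,\cL^\vee)$, which is dual to $\cP$ up to a shift. These conditions characterize sums of intersection complexes on strata of dimension $2e$. The level drops by $c_S$ because $\dim N_0=\dim S$ by (b). Finally, $\cM$ has finite monodromy.
\end{proof}

\section{Residues}\label{sec:res}

In this section $M$ is compact. We define the objects $I_M$ and $V(M)$ which appear in Theorem~\ref{thm:main}.

\subsection{Residues at a singular value.}
Suppose first that the stabilizer above $U$ is finite, of order $n_0$. Take a generic $\epsilon\in\ft^*$, so that $s\epsilon$ is a regular value of $\mu_T$ for all small $s>0$. Let $M_{s\epsilon}=\mu_T^{-1}(s\epsilon)/T$, with Kirwan map $\kappa_{s\epsilon}$, and put
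\begin{equation}\label{eq:I}
I_M(\eta)=\frac{n_0}{|\mathcal W|}\int_{M_{s\epsilon}}\kappa_{s\epsilon}(\varpi\eta).
\end{equation}
Here $\mathcal W$ is the Weyl group, and $\varpi\in H^*_T$ is the product of the Euler classes of all the root spaces. The integral is the orbifold one, so it includes division by the order of the generic stabilizer. The value does not depend on the small number $s$, and it vanishes on homogeneous classes of degree other than $2d$.

The reduced symplectic class of $M_{s\epsilon}$ is $\kappa_{s\epsilon}(\tilde\omega-is\epsilon)$. So \eqref{eq:JK}, applied to the moment map $\mu_T-s\epsilon$, gives
\begin{equation}\label{eq:Ires}
I_M(\eta e^{\tilde\omega})=c\lim_{s\to0^+}\res^\Lambda\Big(\varpi(X)\sum_F e^{i(\mu_T(F)-s\epsilon)(X)}\int_F\frac{\iota_F^*(\eta e^{\omega})}{e(\nu(F))}\,[dX]\Big)
\end{equation}
with $c\ne0$. For $\eta$ of degree $2d$ the left side is $I_M(\eta)$.

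Suppose next that the stabilizer above $U$ is infinite. Take $N$, $L$ and $\phi$ for $S=U$. Since $L$ has a finite stabilizer in $Z_N$, the functional $I_N$ is already defined. We put $I_M(\eta)=I_N(\eta|_N)/\deg\phi$, where $\deg\phi$ is the degree of the covering $\phi^{-1}(U)\to U$.

In general $I_M$ depends on $\epsilon$. We will use only the following two properties, which hold for every choice. The proof is a local form of Martin's argument \cite{Ma}.

\begin{lemma}\label{lem:lift}
The number $I_M(\eta)$ depends only on $\eta|_Z$. The resulting functional on $H^{2d}_K(Z)$ satisfies $I_M(\pi^*a)=\int_{M_0}a$ for all $a\in H^{2d}(M_0)$.
\end{lemma}

\begin{proof}
The second case of the definition reduces to the first, because $\phi$ preserves the symplectic orientations over $U$. In the first case write $\mu=(\mu_T,\mu_\perp)$ with $\mu_\perp:M\to\ft^\perp$, and factor $\varpi=\varpi_+\varpi_-$ into positive and negative roots. Then $\varpi_+$ is the Euler class of $\ft^\perp$. It is represented on $M$ by $\mu_\perp^*\tau$, where $\tau$ is an equivariant Thom form on $\ft^\perp$ with support as small as we like. For small $s$ the integrand of \eqref{eq:I} is then supported in $\mu^{-1}(B_\delta)$. As this set retracts onto $Z$, the first claim follows.

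The group $H^{2d}(M_0)=H^{2d}_c(U)$ is one-dimensional. At a point above $U$ the model \eqref{eq:model} is $T^*(K/H)\times W$, with $|H|=n_0$ and $W=W^H$. Let $\sigma$ be a top degree form of integral one on $W$, with small support. Its pullback to the model extends by zero to $\mu^{-1}(B_\delta)$ for small $\delta$, and it restricts on $Z$ to $\pi^*$ of the generator. In the model $\mu_\perp$ is transverse to zero, and its zero set in $M_{s\epsilon}$ is $(T\backslash K/H)\times W$. As in \cite{Ma}, the orientation of this zero set is the one for which $\varpi_-$ is the Euler class of the tangent bundle of $T\backslash K$. Hence
\[
\int_{M_{s\epsilon}}\kappa_{s\epsilon}(\sigma\,\varpi_-\,\mu_\perp^*\tau)=\frac{\chi(T\backslash K)}{|H|}=\frac{|\mathcal W|}{n_0}.\qedhere
\]
\end{proof}

\subsection{Admissible classes.}
Let $S$ be a stratum, with $H$, $N$ and $L$ as in Section~\ref{sec:fixed}. The group $L\times H$ acts on $N$ through its homomorphism to $K$, and $H$ acts trivially. So a class $\eta\in H^*_K(M)$ restricts to a sum
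\[
\sum_j\eta_{S,j},\qquad \eta_{S,j}\in H^*_L(N)\otimes H^j_H .
\]
We extend $I_N$ to such classes linearly over $H^*_H$. Put $b_S=\max(c_S,1)$; this differs from $c_S$ only for $S=U$.

\begin{defn}\label{def:adm}
A class $\eta\in H^*_K(M)$ is \emph{admissible} if, for every stratum $S$ whose stabilizer $H$ is infinite,
\begin{equation}\label{eq:adm}
I_N(\gamma\,\eta_{S,j})=0\qquad\text{for all }j\ge b_S\text{ and all admissible }\gamma\in H^*_L(N).
\end{equation}
The admissible classes form the graded subspace $V(M)$.
\end{defn}

This is a definition by induction on $\dim K$, since $\dim L<\dim K$ when $H$ is infinite. Proposition~\ref{prop:V} will show that $V(M)$ does not depend on the choices made.

\begin{remark}\label{rem:torus}
Each expression in \eqref{eq:adm} is a residue of the form \eqref{eq:Ires}. For a torus the sum in that residue runs over the components of $M^T$ contained in $N$. So both $V(M)$ and the form $I_M(\alpha\beta)$ are computed from restrictions to $M^T$. One may equally evaluate the integrals \eqref{eq:I} by any dendrite formula of \cite{GK,JKo}. Theorem~\ref{thm:main} therefore extends all those formulas to singular values.
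\end{remark}

\section{A generalization of Kirwan surjectivity}\label{sec:surj}

In this section we prove Theorem~\ref{thm:surj}, assuming only that $\mu$ is proper.

\subsection{The choice of the auxiliary variety.}
We need a variety which has few unstable points and which destroys all infinite stabilizers.

\begin{lemma}\label{lem:Y}
For every $r\geq1$ there is a smooth connected $K_\CC$-invariant subvariety $Y$ of the projective space of a unitary $K$-module, with Fubini-Study moment map $\mu_Y$, such that:
\begin{enumerate}
\item[(a)] the unstable points of $Y$ have complex codimension at least $r$;
\item[(b)] if $(m,y)\in M\times Y$ with $|\mu(m)|\le1$, and a maximal torus $R$ of the stabilizer of $(m,y)$ is nontrivial, then $\mu_Y(y)|_{\fr}\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_1$ be a faithful unitary $K$-module, and let $E=(E_1\oplus E_1^*)^{\oplus n}$ with $n=r+\dim K$. For each nonzero $\xi\in\ft$, the sum $E_{\xi\ge0}$ of the weight spaces on which $\xi$ is nonnegative has codimension at least $n$. There are finitely many such subspaces. By the Hilbert-Mumford criterion their $K_\CC$-translates contain every vector which is not stable. So the points of $\PP(E)$ which are not stable have codimension at least $r$.

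Let $Y=\PP(E)\times K/T$. The stabilizers in $T$ of the points $(m,y)$ with $|\mu(m)|\le1$ have finitely many Lie algebras, by compactness. Let $\fr_1,\dots,\fr_l$ be the nonzero ones. Choose a regular dominant weight $\lambda$ such that $w\lambda|_{\fr_i}\ne0$ for all $i$ and all $w\in\mathcal W$. Embed $K/T$ in $\PP(E_\lambda)$, where $E_\lambda$ is the irreducible module of highest weight $\lambda$, and embed $Y$ in $\PP(S^kE\otimes E_\lambda)$ with $k$ large.

For large $k$, every point of $Y$ above a stable point of $\PP(E)$ is stable \cite[Proposition~2.18]{MFK}. This gives (a). The $T$-fixed points of $Y$ are lines of weight $k\chi+w\lambda$, where $\chi$ is a weight of $E$. For large $k$ none of these weights vanishes on any $\fr_i$. In (b) we may conjugate $R$ into $T$, and then $\fr$ is one of the $\fr_i$. The function $\mu_Y|_\fr$ is constant on the component of $Y^R$ through $y$, and this component contains a $T$-fixed point. This gives (b).
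\end{proof}

\subsection{Nearby reductions.}
Fix $r$ and $Y$ as in the lemma, and let
\[
\bZ=\{(m,y,t)\in M\times Y\times[0,\infty)\ :\ \mu(m)+t\mu_Y(y)=0\}.
\]
The part where $t=0$ is $Z\times Y$. Let $\cZ$ be the part where $t>0$. Denote by $\iota$ and $j$ the inclusions of $(Z\times Y)_K$ and $\cZ_K$ in $\bZ_K$, and by $\pi_Y$ the projection $(Z\times Y)_K\to M_0$. Define complexes on $M_0$ by
\[
\cC_Y=R\pi_{Y*}\CC,\qquad \Psi=R\pi_{Y*}\,\iota^*Rj_*\CC .
\]
Adjunction gives a morphism $\psi:\cC_Y\to\Psi$. The equivariant hyperplane class $\theta\in H^2_K(Y)$ gives a morphism $\theta:\Psi\to\Psi[2]$. Put $D=\dim_\CC Y+\frac12\dim M-\dim K$.

\begin{lemma}\label{lem:local}
The complex $\Psi$ is bounded and constructible. Near each point $[x]$ it is isomorphic to $Rf_*\CC$, where $f:Q\to A$ is a projective morphism and $Q$ is an irreducible variety of dimension $D$ with finite quotient singularities. Under this isomorphism $\theta$ acts as an $f$-ample class. The morphism $\psi$ is an isomorphism on cohomology sheaves in degrees at most $2r-2$.
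\end{lemma}

\begin{proof}
In the model \eqref{eq:model} at $x$, the equation of $\bZ$ determines the coordinate in $\fm$. What remains of it is
\[
\mu_W(w)+t\mu_Y(y)|_\fh=0 .
\]
Let $\bZ_W\subset W\times Y\times[0,\infty)$ be the set of solutions, and $\cZ_W$ the part where $t>0$. Near $Kx\times Y\times\{0\}$ we have $\bZ=K\times_H\bZ_W$. So near $[x]$ we may compute $\Psi$, $\psi$ and $\theta$ from the $H$-space $\bZ_W$. This space is a product with $W^H$, so the cohomology sheaves of $\Psi$ are locally constant along the strata. It is also preserved by the scaling $(w,y,t)\mapsto(sw,y,s^2t)$, $s>0$.

We claim that $H$ has finite stabilizers on $\cZ_W$. After scaling, a given point $(w,y,t)$ corresponds to a point $(m,y,t)\in\cZ$ with $m$ near $x$ and with the same stabilizer. A maximal torus $R$ of that stabilizer fixes $w$, so $\mu_W(w)|_\fr=0$. Hence $\mu_Y(y)|_\fr=0$, and $R$ is trivial by Lemma~\ref{lem:Y}(b).

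Let $Q=(W\times Y)\red H_\CC$, linearized by $\mathcal O_Y(1)$. It is projective over $A$, and a multiple of $\theta$ descends to a relatively ample class. The semistable set $(W\times Y)^{ss}$ contains $W\times Y^{ss}$, so its complement has codimension at least $r$. For each $t>0$, the slice of $\cZ_W$ at $t$ lies in the semistable set and meets each closed orbit of that set in exactly one $H$-orbit. This is the Kempf-Ness theorem in the form of \cite[Section~6]{King}, applied to the product of $W$ with the affine cone over $Y$. By the claim, all semistable points are stable. So $Q$ is irreducible with finite quotient singularities, and its dimension is $\dim_\CC W+\dim_\CC Y-\dim H=D$.

The maps $q$ and $\mu_W$ are homogeneous for positive scalings, and their only common zero is the origin. So $(q,\mu_W)$ is proper, and hence so is
\[
h:\bZ_W/H\to A\times[0,\infty),\qquad h[w,y,t]=(q(w),t).
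\]
The continuous bijection $\cZ_W/H\to Q\times(0,\infty)$ is thus proper, so it is a homeomorphism. It identifies $h$ with $f\times\mathrm{id}$. Over $t=0$ the map $h$ induces $\pi_Y$. By proper base change, $\Psi$ is the restriction to $A\times\{0\}$ of the direct image of $\CC$ under
\[
(\cZ_W)_H\longrightarrow Q\times(0,\infty)\longrightarrow A\times[0,\infty).
\]
The first arrow takes $\CC$ to $\CC$, because the stabilizers are finite. It follows that $\Psi\cong Rf_*\CC$, compatibly with $\theta$.

It remains to compute $\psi$ at $[x]$. The stalk of $\Psi$ is the limit, as $\delta\to0$, of the $H$-equivariant cohomology of $\cZ_W\cap\{|w|^2+t<\delta\}$. By scaling, each term is
\[
H^*_H(\cZ_W)=H^*(Q)=H^*_H\big((W\times Y)^{ss}\big).
\]
The stalk of $\cC_Y$ is $H^*_H(Y)=H^*_H(W\times Y)$, and $\psi$ is restriction to the semistable set. The bound on the codimension finishes the proof.
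\end{proof}

\subsection{The decomposition.}
We first split $\Psi$, and then pass to $\cC$.

\begin{lemma}\label{lem:split}
The complex $\Psi$ is a finite direct sum of blocks.
\end{lemma}

\begin{proof}
The variety $Q$ is a rational homology manifold, so the decomposition theorem and the relative hard Lefschetz theorem \cite[6.2.5 and 6.2.10]{BBD} apply to $Rf_*\CC$. Perverse cohomology commutes with restriction to open sets. So by Lemma~\ref{lem:local} the globally defined morphisms
\[
\theta^k:\pH^{D-d-k}(\Psi)\to\pH^{D-d+k}(\Psi),\qquad k\ge0,
\]
are isomorphisms. Deligne's criterion \cite{De} states that a bounded object with this property, in any triangulated category with a $t$-structure, is the sum of its shifted cohomology objects. Thus $\Psi\cong\bigoplus_k\pH^k(\Psi)[-k]$.

By the decomposition theorem, $\cP=\pH^k(\Psi)$ is locally a sum $\bigoplus_e\cP_e$, where $\cP_e$ is a sum of intersection complexes of subvarieties of complex dimension $e$. As a summand of $\cP$, each $\cP_e$ is constructible for our strata. It is therefore the intermediate extension of a local system on the strata of complex dimension $e$. By (P2) the local projectors onto $\cP_e$ agree on overlaps. Morphisms of perverse sheaves glue \cite[Section~2.1]{BBD}, so the splitting is global. Hence $\cP$ is a sum of blocks.
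\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surj}]
The projection $(Z\times Y)_K\to Z_K$ is a bundle with fiber $Y$. Multiplication by $\theta^{\dim_\CC Y}$, followed by integration along the fiber, is a left inverse of $\cC\to\cC_Y$ up to the nonzero factor $\deg Y$. So $\cC$ is a direct summand of $\cC_Y$.

Fix $k$, and choose $r$ with $2r-2-d>k$. By Lemma~\ref{lem:local}, the cone of $\psi$ has no cohomology sheaves in degrees below $2r-2$. It therefore lies in ${}^pD^{\ge k+1}$, and ${}^p\tau_{\le k}\psi$ is an isomorphism. Thus ${}^p\tau_{\le k}\cC$ is a direct summand of ${}^p\tau_{\le k}\Psi$. By Lemma~\ref{lem:split} and (P2), $\pH^k(\cC)$ is a sum of blocks. Moreover the composition
\[
\pH^k(\cC)[-k]\to\pH^k(\Psi)[-k]\to{}^p\tau_{\le k}\Psi\to{}^p\tau_{\le k}\cC\to\cC
\]
induces the identity on $\pH^k$. The sum of these morphisms over all $k$ is an isomorphism. We obtain
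\begin{equation}\label{eq:dec}
\cC\cong\bigoplus_{S}\bigoplus_{j\ge0}IC(S,\cL_{S,j})[-j],
\end{equation}
where $\cL_{S,j}$ is a direct summand of $\cH^j(\cC)|_S$. Only the blocks with support $U$ are nonzero over $U$. So $\cL_{U,0}=\cH^0(\cC)|_U=\CC$, and the corresponding block is $IC$.

Now let $\cC\to IC$ be any morphism which is nonzero in degree zero over $U$. There is at least one, namely the projection in \eqref{eq:dec}, and the morphism of \cite{KW} is of this kind. By (P2) its restriction to the summand $IC$ is a nonzero scalar. So it induces a surjection $H^*_K(Z)\to IH^*(M_0)$, which we compose with the surjection $H^*_K(M)\to H^*_K(Z)$.
\end{proof}

\section{Jeffrey-Kirwan localization at a singular value}\label{sec:loc}

From now on $M$ is compact. We find a summand of $\cC$ on which $I_M$ computes the intersection pairing, and then show that it corresponds to the admissible classes.

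\subsection{The choice of the summand.}
Fix a decomposition \eqref{eq:dec}. The block indexed by $(S,j)$ has level $j-c_S$. Let $\cC_{\le k}$ be the sum of the blocks of level at most $k$. Let $p:\cC\to IC$ be the projection, which is the identity in degree zero over $U$. Write
\[
\cC=\cA\oplus\cB,\qquad \cA=\cC_{\le-1}\oplus IC,
\]
so that $\cB$ is the sum of the blocks with $j\ge b_S$. By (P1) and (P2) there are no nonzero morphisms $\cA\to\cB$ or $\cC_{\le-1}\to IC$. Consequently the subspace $H^*(\cA)\subset H^*_K(Z)$ and the surjection $p:H^*(\cA)\to IH^*(M_0)$ do not depend on the decomposition.

\begin{lemma}\label{lem:pair}
If $\alpha\in H^*(\cA)$ and $\beta\in H^*(\cC_{\le0})$, then $I_M(\alpha\beta)=\langle p\alpha,p\beta\rangle$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lift}, $I_M$ is a functional on $H^{2d}(M_0,\cC)$. By Verdier duality it is induced by a morphism $\cC\to\mathcal D[-2d]$. Composing with the product $\cC\otimes\cC\to\cC$, we see that the form $I_M(\alpha\beta)$ is induced by a morphism $\cA\to\DD\cC_{\le0}$.

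By (P3) the target is a sum of blocks of level at least zero, and the only one of level zero with support $U$ is $\DD IC$. By (P1) and (P2) the morphism has just one possibly nonzero component, $IC\to\DD IC$, and this is determined over $U$. There it is the composition $\CC\to\cC\to\mathcal D[-2d]$. By Lemma~\ref{lem:lift} this composition is the fundamental class. So the component is the isomorphism in (P3).
\end{proof}

\subsection{Detecting the summand by residues.}
The next proposition is what makes the summand $\cA$ computable.

\begin{prop}\label{prop:V}
A class $\eta\in H^*_K(M)$ is admissible if and only if $\eta|_Z\in H^*(\cA)$.
\end{prop}

\begin{proof}
We use induction on $\dim K$. Let $S$ be a stratum with infinite stabilizer $H$. Denote by $\cC_N$, $\cA_N$ and $p_N$ the objects defined above for the action of $L$ on $N$. By induction and the surjectivity of $H^*_L(N)\to H^*_L(Z_N)$, the admissible classes on $N$ restrict onto $H^*(\cA_N)$. So by Lemma~\ref{lem:lift}, condition \eqref{eq:adm} depends only on $\eta|_Z$, and it reads
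\begin{equation}\label{eq:adm2}
I_N(\gamma\,\eta_{S,j})=0\qquad\text{for all }j\ge b_S\text{ and }\gamma\in H^*(\cA_N).
\end{equation}
From here on $\eta$ denotes a class in $H^*_K(Z)$.

The map $(Z_N)_L\times BH\to Z_K$ covers $\phi$. By the K\"unneth formula, $\eta\mapsto\eta_{S,j}$ is therefore induced by a morphism
\[
\rho_j:\cC\longrightarrow\phi_*\cC_N[-j]\otimes H^j_H .
\]
By Lemma~\ref{lem:phi}(c), a block of $\cC_N$ of level $l$ contributes blocks of level $l+j-c_S$ to the target. Their supports have dimension at most $\dim S$.

Suppose that $\eta\in H^*(\cA)$ and $j\ge b_S$. The blocks of $\cC_N$ with $l\ge0$ contribute blocks of level at least zero. Level zero occurs only if $j=c_S$, in which case $S\neq U$ and the support is not $U$. By (P1) and (P2), $\cA$ has no nonzero morphism to any of these blocks. So $\eta_{S,j}\in H^*((\cC_N)_{\le-1})\otimes H^j_H$, and Lemma~\ref{lem:pair} for $N$ gives \eqref{eq:adm2}.

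Conversely, suppose that $\eta$ satisfies \eqref{eq:adm2} for all $S$. Subtracting its component in $H^*(\cA)$, we may assume that $\eta\in H^*(\cB)$. Suppose that $\eta\ne0$. Among the blocks in which it has a nonzero component, choose one of greatest level $k$, say
\[
\cP=IC(S,\cL_{S,j})[-j],\qquad j=c_S+k\ge b_S .
\]
The stalks of $\cL_{S,j}$ lie in $H^j_H$ and $j\geq 1$, so $H$ is infinite. We have $\eta\in H^*(\cC_{\le k})$. The blocks of $\cC_N$ with $l>0$ contribute blocks of level greater than $k$, so (P1) gives
\begin{equation}\label{eq:le0}
\eta_{S,j}\in H^*((\cC_N)_{\le0})\otimes H^j_H .
\end{equation}

Compose $\rho_j$ with $\phi_*p_N$ and then with the projection $\phi_*IC_{N_0}\to IC(S,\cM)$. The result is a morphism
\[
\bar\rho:\cC_{\le k}\longrightarrow IC(S,\cM)[-j]\otimes H^j_H
\]
to a block of level $k$ with support $S$. By (P1) and (P2) it vanishes on all blocks of $\cC_{\le k}$ except $\cP$. On $\cP$ it is given by a map of local systems $\cL_{S,j}\to\cM\otimes H^j_H$.

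We claim that this map is injective. By Lemma~\ref{lem:phi}(b), $L$ has finite stabilizers above $\phi^{-1}(S)$, so $(\phi_*\cC_N)|_S=\cM$. Our map is thus the restriction to $\cL_{S,j}$ of the map $\cH^j(\cC)|_S\to\cM\otimes H^j_H$ induced by $\rho_j$. At $[x]$, the component of the latter which belongs to the orbit $Lx$ is the restriction
\[
H^j_H=H^j_K(Kx)\to H^j_{L\times H}(Lx)=H^j_H .
\]
This is the identity. As $S$ is connected, the claim follows.

Since $\cM\otimes H^j_H$ is semisimple, the injection has a left inverse. By (P2) so does $\bar\rho|_\cP$. Hence $\bar\rho(\eta)\ne0$, and therefore $p_N(\eta_{S,j})\ne0$. The intersection pairing of $N_0$ is nondegenerate, and $p_N$ maps $H^*(\cA_N)$ onto $IH^*(N_0)$. So by \eqref{eq:le0} and Lemma~\ref{lem:pair} there is $\gamma\in H^*(\cA_N)$ with $I_N(\gamma\,\eta_{S,j})\neq0$. This contradicts \eqref{eq:adm2}.
\end{proof}

\subsection{The localization formula.}
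We can now finish the proof of Theorem~\ref{thm:main}. For $\eta\in V(M)$ put $\kappa_0(\eta)=p(\eta|_Z)$. By Proposition~\ref{prop:V} and the surjectivity of $H^*_K(M)\to H^*_K(Z)$, restriction maps $V(M)$ onto $H^*(\cA)$. So $\kappa_0$ is independent of all choices and is onto. Lemma~\ref{lem:pair} gives \eqref{eq:pairing}. Since the intersection pairing is nondegenerate, the kernel of $\kappa_0$ is the radical.

Multiplication by $\tilde\omega|_Z=\pi^*\omega_0$ preserves the cohomology of each block. So it preserves $V(M)$, and $\kappa_0(\beta\tilde\omega)=\kappa_0(\beta)\omega_0$. Thus the left side of \eqref{eq:main} equals $I_M(\alpha\beta e^{\tilde\omega})$. We evaluate this by \eqref{eq:Ires}, applied to $M$ if the stabilizer above $U$ is finite and to $N$ if it is not. This proves Theorem~\ref{thm:main}.\qed

\begin{remark}
For a weakly balanced action, \cite{KW} shows that $\cA=IC$ and that $H^*(\cA)$ is Kiem's subspace of $H^*_K(Z)$. So in that case \eqref{eq:main} is the formula of \cite{JKKW}. As a further consequence of surjectivity, $IH^*(M_0)$ vanishes in odd degrees whenever $H^*(M)$ does, for instance when $M^T$ is finite.
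\end{remark}

\subsection{Two examples.}
The first example shows that the bound in Definition~\ref{def:adm} cannot be raised. The second shows that the inductive form of the definition cannot be replaced by the vanishing condition of \cite{Kiem,KW,JKKW}.

\begin{example}\label{ex:sharp}
Let $K=S^1$, and let $u$ generate $H^2_K$. Suppose that $\dim M=4n+2$ and that the only fixed point in $Z$ is an isolated point $x$ with weights of both signs. Then $c_{[x]}=2n$, and $\eta$ is admissible exactly when $\eta|_x$ is a polynomial in $u$ of degree less than $n$. For $\eta=u^n$, the values of $I_M(\eta^2)$ for $\epsilon>0$ and for $\epsilon<0$ differ by a nonzero multiple of the residue of $u^{2n}du/u^{2n+1}$. So no formula valid for every generic $\epsilon$ can allow even this one further degree.
\end{example}

\begin{example}\label{ex:kiem}
The subspace of \cite{Kiem,KW,JKKW} is defined by asking, in effect, that $\eta_{S,j}$ itself vanish on $Z_N$ for $j\ge b_S$. Let $T=(S^1)^2$ act on $\CC^9$ with weights
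\[
(1,0),\quad(0,1),\quad(1,1),\quad(-1,0)\text{ three times},\quad(0,-1)\text{ three times}.
\]
Let $M=\PP(\CC\oplus\CC^9)$, with the moment map which vanishes at $x=[1:0]$. Then $d=7$. The points of $Z$ with infinite stabilizer lie in two copies of $\PP^4$. Each contains $x$ and is fixed by one of the two coordinate circles. Their reductions have complex dimension $3$, so the corresponding strata have $c_S=4$.

Let $\eta\in H^6_T(M)$ satisfy the vanishing condition. Then $\eta|_x$ is a cubic form in two variables which has degree at most one in each of them. So $\eta|_x=0$. It follows that the image of $\eta$ under any morphism $\cC\to IC$ has zero germ at $[x]$.

On the other hand, take $\epsilon=(2,1)$, and let $g:M_{s\epsilon}\to M_0$ be the birational morphism of geometric invariant theory. It is bijective away from the two threefolds. At their points other than $[x]$, the circle acts on the slice with nonzero weights $1,1,-1,-1,-1$, and the fiber of $g$ has dimension one. The components of $g^{-1}[x]$ correspond to the maximal sets of weights which lie in an open half-plane and span a cone containing $\epsilon$. These sets are
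\[
\{(1,0),(0,1),(1,1)\}\qquad\text{and}\qquad\{(1,0),(1,1),(0,-1),(0,-1),(0,-1)\},
\]
and the components have complex dimensions $1$ and $3$. Since $2\cdot1<4$ and $2\cdot3<7$, the map $g$ is small. Hence $IC\cong Rg_*\CC$ \cite{GM}.

The cube of an ample class on $M_{s\epsilon}$ is nonzero on $g^{-1}[x]$. It is therefore a class in $IH^6(M_0)$ with nonzero germ at $[x]$. So the classes which satisfy the vanishing condition do not map onto $IH^*(M_0)$, although by Theorem~\ref{thm:main} the admissible classes do.
\end{example}

\end{document}
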